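\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sO}{\mathsf{O}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

\title{A uniformly positive proportion of monic odd-degree hyperelliptic curves of genus $g$ have no unexpected points of degree at most $g-2$}
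\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\delta_{g,d}(K)$ be the lower density of monic odd-degree hyperelliptic curves of genus $g$ over a number field $K$ whose only points of degree at most $d$ are the point at infinity and pullbacks from $\P^1$. Laga and Swaminathan proved that $\delta_{g,2}(\Q)\geq 2^{-4g^2-6g-7}$ for $g\geq4$. We prove that $\delta_{g,g-2}(\Q)>1/200$ for every $g\geq3$, and that $\delta_{g,d}(\Q)\geq 3/4-o(1)$ when $g-d\to\infty$, however slowly. For $K\neq\Q$ we reach the full range $d\leq g-1$: the density $\delta_{g,g-1}(K)$ is bounded below by an absolute positive constant, and for each fixed $g\geq2$ it tends to $1$ exponentially fast in $[K:\Q]$.
\end{abstract}

\section{Introduction}

Faltings' theorems \cite{Fal83,Fal91} show that the points of low degree on a curve over a number field are finite in number unless there is a geometric reason for them. One expects a typical curve in a large family to have no such sporadic points at all. We study this expectation for the family
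\[
\mc F_g(K)=\{C\colon y^2=f(x)=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1}\mid a_i\in\O_K,\ \operatorname{disc}f\neq0\},
\]
where $g\geq2$ and $K$ is a number field of degree $n$. We order it by the height $\max_{i,\sigma}|\sigma(a_i)|^{1/i}$, with $\sigma$ running over the complex embeddings of $K$. Every member has a rational point $P_\infty$ at infinity. For $K=\Q$, Poonen and Stoll \cite{PS14} treated the rational points of these curves, and Laga and Swaminathan \cite{LS24} treated their quadratic points. Here we treat all degrees less than $g$, with bounds that are uniform in $g$ and $K$.

\subsection{Results}

As in \cite{GM19,LS24}, a closed point $P$ of $C$ is called \emph{expected} if $P=P_\infty$ or $[K(P):K(x(P))]=2$, and \emph{unexpected} otherwise. Let $\delta_{g,d}(K)$ be the lower density of the curves in $\mc F_g(K)$ that have no unexpected point of degree at most $d$. The main theorem of \cite{LS24} is that $\delta_{g,2}(\Q)>0$ for $g\geq4$, and its proof gives the lower bound $2^{-4g^2-6g-7}$.

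\begin{theorem}\label{thm-Q}
Let $1\leq d\leq g-2$.
\begin{enumerate}
\item[$(a)$] We have $\delta_{g,d}(\Q)>1/200$.
\item[$(b)$] For every $\varepsilon>0$ there is a $k$ such that $\delta_{g,d}(\Q)>3/4-\varepsilon$ whenever $d\leq g-k$.
\item[$(c)$] We have $1-\delta_{g,d}(\Q)\ll d\min(g^3,2^d)\,2^{d-g}$. In particular, $\delta_{g,2}(\Q)=1-O(2^{-g})$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-K}
There is an absolute constant $\kappa>0$ such that the following hold for every number field $K$ of degree $n$ and all $1\leq d\leq g-1$.
\begin{enumerate}
\item[$(a)$] If $K\neq\Q$, then $\delta_{g,d}(K)\geq\kappa$.
\item[$(b)$] We have $\delta_{g,d}(K)\geq1-2\exp\big(-\kappa\,n(g-d)/\log g\big)$.
\item[$(c)$] If $2$ is unramified in $K$, then $\delta_{g,d}(K)\geq1-2^{1-n/20}$.
\end{enumerate}
\end{theorem}

Implied constants are absolute throughout, except in \S\ref{sec-count}.

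The range $d\leq g-1$ in Theorem~\ref{thm-K}$(b)$ and $(c)$ should be optimal. Indeed, a curve has no unexpected point of degree at most $g$ only if its Jacobian has trivial Mordell--Weil group, and half of the Jacobians are expected to have rank one. Conjecturally $\delta_{g,d}(K)=1$ whenever $d<g$. We do not prove this for any fixed $(K,g,d)$, and our theorems say nothing when $K=\Q$ and $d=g-1$.

\subsection{Methods}

Let $J$ be the Jacobian of $C$, and let $\Theta_d\subset J$ be the variety of classes $[D-dP_\infty]$ with $D$ effective of degree $d$. A function whose only pole is at $P_\infty$, of order at most $2g$, is a polynomial in $x$. Hence an unexpected point of degree at most $d<g$ gives a nonzero element of $\Theta_d(K)$. We show that $\Theta_d(K)=\{0\}$ for many curves in three steps.
\begin{enumerate}
\item A point of $\Theta_d(K)$ that is not torsion of odd order has the form $2^kQ$, where $Q$ has nonzero class in $\Sel_2J$. An equidistribution bound for Selmer elements (\S\ref{sec-count}) reduces the problem to bounding the proportion $\beta$ of $2$-adic classes in which such a $Q$ can lie; see Proposition~\ref{prop-crit}.
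\item We work on the Weierstrass model $y^2=f(x)$ above $2$, without resolving its singularities. There the hyperelliptic involution is trivial modulo $2$, which makes the logarithm integral, and $\Theta_d$ has determinantal equations whose linear parts are Hankel matrices (\S\ref{sec-local}). Counting kernel vectors of these matrices takes the place of Weierstrass preparation and bounds $\beta$ for every reduction type (\S\ref{sec-all}).
\item The model is regular for at least half of all $f$. For these we compute $\beta$ nearly exactly, using a closed formula for the reduction of the logarithm (\S\ref{sec-reg}). This gives the bounds that do not depend on $g$.
\end{enumerate}

\subsection{Previous work}

Step 1 is the method of Poonen and Stoll \cite{PS14}, which builds on an idea of McCallum \cite{McC94}. They proved that $\delta_{g,1}(\Q)>0$ for $g\geq3$ and that $\delta_{g,1}(\Q)=1-O(g2^{-g})$. We use the formulation through division points due to Stoll \cite{Sto17}. Laga and Swaminathan \cite{LS24} extended the method to subvarieties of abelian varieties and applied it to $\Theta_2$ for a family with good reduction at $2$. They also identified arbitrary reduction at $2$ as the obstacle to better bounds. Earlier, Gunther and Morrow \cite{GM19} had given conditional bounds for the number of unexpected points on a positive proportion of curves.

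Over $\Q$, the equidistribution theorem is due to Bhargava and Gross \cite[Theorem~12.4]{BG13}. Bhargava, Shankar and Wang \cite{BSW26} have bounded the average size of $\Sel_2J$ by $3$ over every number field. We need local conditions on the Selmer elements and a different height, so we include a proof in \S\ref{sec-count}. It is the argument of these authors in adelic form (compare \cite{Poo13}), and we claim no novelty for it.

The determinantal description of $\Theta_d$ goes back to Kempf \cite{Kem73}. Budur and Doan \cite{BD26} have shown that, for smooth complex hyperelliptic curves, $\Theta_d$ is locally a Hankel determinantal variety. We need only a first-order version, but on a singular model in mixed characteristic. The facts that we use about Hankel matrices over finite fields are taken from Elkies \cite{Elk02}.

\section{Local equations for \texorpdfstring{$\Theta_d$}{Theta} and the \texorpdfstring{$2$}{2}-adic logarithm}\label{sec-local}

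In this section we describe $\Theta_d$ on each residue polydisk of $J$, and then compute the logarithm at places above $2$.

Let $F/\Q_p$ be a finite extension with ring of integers $R$, uniformizer $\pi$ and residue field $\F_q$. Put $|\varpi|=1/\#(R/\varpi)$ for nonzero $\varpi\in R$. A bar denotes reduction modulo $\pi$, and a vector over $R$ is \emph{primitive} if its reduction is nonzero. Let $\mc B$ be the space of monic separable $f\in R[x]$ of degree $2g+1$, with its Haar probability measure.

For $f\in\mc B$, let $\mc C/R$ be the model $y^2=f(x)$ in the weighted projective plane $\P(1,g+1,1)$. Its fibers are geometrically integral, since $f$ has odd degree. So $\mc C$ is normal, and $\mc J=\Pic^0_{\mc C/R}$ is a smooth separated group scheme with generic fiber $J$ \cite[Chapters~8--9]{BLR90}. Its Lie algebra $L=\HH^1(\mc C,\O)$ has the \v Cech basis $yx^{-i-1}$, $0\leq i<g$. We regard $\lambda=\sum\lambda_iyx^{-i-1}$ as the linear form on polynomials of degree less than $g$ with $\lambda(x^i)=\lambda_i$. Up to sign, $\lambda(h)$ is the Serre pairing of $\lambda$ with $h\,dx/2y$. Put
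\[
G=J(F),\qquad G^0=\mc J(R),\qquad G(\varpi)=\ker\big(\mc J(R)\to\mc J(R/\varpi)\big).
\]
The cosets of $G(\pi)$ in $G$ are called \emph{polydisks}. We choose formal coordinates $z=(z_0,\dots,z_{g-1})$ on $\mc J$ that induce the coordinates $\lambda_i$ on $L$. They identify the sets $G(\pi)$ and $\pi L$.

A \emph{Mumford triple} of degree $e\leq g$ over a ring is a triple of polynomials $(U,V,W)$ with $U$ and $W$ monic of degrees $e$ and $2g+1-e$, and with $\deg V<e$. It is a triple \emph{for $f$} if $f=V^2+UW$. Over $F$, such a triple represents the class $[D-eP_\infty]$, where $D=\{U=0,\ y=V\}$ \cite{Mum84}.

The triples for $\bar f$ over $\F_q$ correspond bijectively to the torsion-free sheaves of rank one and Euler characteristic $1-g$ on the special fiber. The sheaf attached to $(U,V,W)$ is $\mc I(-eP_\infty)$, where $\mc I$ equals $\O$ near $P_\infty$ and has $\F_q[x]$-basis $1,(y+V)/U$ on the affine part. (To see this in any characteristic, scale a fractional ideal so that $1$ is an element of least pole order at $P_\infty$.) The sheaf is invertible if and only if $\gcd(U,2V,W)=1$.

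Each $T\in G$ extends to a reflexive sheaf $\mc M_T$ on $\mc C$, whose special fiber is a sheaf of this kind. We call its triple the \emph{reduction} of $T$. It depends only on the polydisk of $T$, so we may speak of the \emph{degree} of a polydisk.

For given $d$, define the Hankel matrix
\[
H(\lambda)=(\lambda_{i+j}),\qquad 0\leq i<g-\lceil d/2\rceil,\quad 0\leq j\leq\lfloor d/2\rfloor .
\]

\begin{lemma}\label{lem-eq}
Let $0\leq d\leq g$, and let $T\in G$ have reduction $(U,V,W)$ of degree $e$. If $e>d$, the polydisk of $T$ does not meet $\Theta_d$. If $e\leq d$, put $a=\lfloor(d-e)/2\rfloor+1$ and $b=a+g-d-1$. Then there is a $b\times a$ matrix $M$ over $R[[z]]$ such that $\dim_F\ker M(z)=h^0(T+z+dP_\infty)$ for all $z\in\pi L$, and
\[
M(z)\equiv\big(z(Ux^{i+j})\big)_{0\leq i<b,\ 0\leq j<a}\pmod{(\pi)+(z)^2}.
\]
If $T=0$, we may take $M(z)\equiv H(z)\pmod{(z)^2}$.
\end{lemma}

\begin{proof}
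The special fiber of $\mc M_T(dP_\infty)$ is $\mc N=\mc I((d-e)P_\infty)$. The function $(y+V)/U$ has a pole of odd order $2g+1-2e>d-e$ at $P_\infty$. So $\HH^0(\mc N)$ consists of the polynomials in $x$ of degree at most $(d-e)/2$. The case $e>d$ follows by semicontinuity.

If $e\leq d$, then $h^0(\mc N)=a$ and $h^1(\mc N)=b$. Twist $\mc M_T(dP_\infty)$ by the universal line bundle over $R[[z]]$. The result is flat over $R[[z]]$, so its cohomology is computed, compatibly with base change, by a minimal complex $M\colon R[[z]]^a\to R[[z]]^b$. The linear term of $M$ modulo $\pi$ is the cup product $\HH^1(\O)\times\HH^0(\mc N)\to\HH^1(\mc N)$.

Multiplication by $U$ embeds $\mc N$ in $\O((d+e)P_\infty)$ and is surjective on $\HH^1$. The target has basis $yx^{-i-1}$ for $0\leq i<g-\lceil(d+e)/2\rceil=b$, so this surjection is an isomorphism. The coefficient of $yx^{-i-1}$ in $Ux^jz$ is $z(Ux^{i+j})$, as required. If $T=0$, then $h^0=a$ on the generic fiber too. Hence $M(0)=0$, and the same computation is valid over $R$.
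\end{proof}

\begin{corollary}\label{cor-lift}
On a polydisk of degree $e$, the variety $\Theta_e$ is the graph of an analytic function of $(z_0,\dots,z_{e-1})\in(\pi R)^e$. Each point of this graph is represented by a Mumford triple of degree $e$ over $R$.
\end{corollary}

\begin{proof}
Take $d=e$, so that $a=1$. The linear forms $z(Ux^i)$, $0\leq i<g-e$, are unitriangular in $z_e,\dots,z_{g-1}$, and Hensel's lemma gives the first claim. For $T$ on the graph, a primitive section $\O\to\mc M_T(eP_\infty)$ is injective on the special fiber. Its cokernel is therefore finite and flat over $R$, with special fiber $\F_q[x]/U$. By Nakayama's lemma the cokernel is $R[x]/\tilde U$ for a monic $\tilde U$ of degree $e$, and $y$ acts on it as a polynomial $\tilde V$. This gives the triple.
\end{proof}

Now let $p=2$, and write $\log\colon G\to L\otimes F$ for the logarithm. For monic $U\in\F_q[x]$ of degree $e\leq g$, let $U^\perp\subset L/\pi L$ be the $e$-dimensional space of linear forms that vanish on the multiples of $U$.

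\begin{lemma}\label{lem-log}
Suppose that $p=2$.
\begin{enumerate}
\item[$(a)$] We have $2G^0\subset G(2)$ and $\#\mc J(\F_q)=q^g$. The formal logarithm of $\mc J$ has coefficients in $R$. Consequently $\log$ maps $G(\varpi)$ isomorphically onto $\varpi L$ for nonzero $\varpi\in\pi R$, and $\log G^0\subset L$.
\item[$(b)$] The induced homomorphism $\psi\colon\mc J(\F_q)\to L/\pi L$ is given on triples by
\[
\psi(U,V,W)(h)=\sum_{U(\alpha)=0}\res_{x=\alpha}\frac{hV}{UW}\,dx .
\]
For fixed coprime $U$ and $W$, the map $V\mapsto\psi(U,V,W)$ is a bijection onto $U^\perp$.
\item[$(c)$] The kernels of $\psi$ and of $\log|_{G^0}$ both have order $\tau=2^{\omega-1}$, where $\omega$ is the number of distinct irreducible factors of $\bar f$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The hyperelliptic involution $\iota$ acts as $-1$ on $\mc J$, and it is the identity on $\mc C_{R/2}$. So $[2]=0$ on $\mc J_{R/2}$. Thus $2G^0\subset G(2)$, and the special fiber of $\mc J$ is unipotent, with $q^g$ points. Moreover $[2](z)=2\ell_1(z)$ with $\ell_1=z+\cdots$ integral. The series $\ell_k=2^{-k}[2^k]$ satisfy $\ell_{k+1}=2^{-k}\ell_1(2^k\ell_k)\equiv\ell_k\pmod{2^k}$. Hence their limit, the formal logarithm, is integral.

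$(b)$ By Corollary~\ref{cor-lift}, we may lift the point to $Q=[D-eP_\infty]$ with a triple $(U,V,W)$ over $R$. The polynomials $U$ and $W$ generate the unit ideal. We have $2Q=[D-\iota D]$. The Cartier divisor $D-\iota D$ is trivial away from $U=0$, and on the affine open set $W\neq0$ it is defined by
\[
\frac{y-V}{y+V}=1-2\,\frac{V(y-V)}{UW}.
\]
So the class of $2Q$ in $G(2)/G(2\pi)\simeq L/\pi L$ is that of the cocycle $yV/(UW)$. Serre duality on $\P^1$ gives the formula. The last claim holds because the residue pairing on $\F_q[x]/U$ is perfect.

$(c)$ By $(b)$, the kernel of $\psi$ consists of the triples with $V=0$. These are the coprime factorizations $\bar f=UW$ with $\deg U\leq g$. The two kernels are isomorphic because $\log\colon G(\pi)\to\pi L$ is bijective.
\end{proof}

When $p=2$, we take the formal logarithm as the coordinate $z$ from now on.

\section{Counting Selmer elements with prescribed images above \texorpdfstring{$2$}{2}}\label{sec-count}

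In this section we prove the form of Selmer equidistribution that we need. For a finite place $v$ of $K$, let $\mc B_v$ be the space $\mc B$ for $F=K_v$. Let $\mc E_v$ be the space of pairs $(f,\xi)$ with $f\in\mc B_v$ and $\xi\in J_f(K_v)/2J_f(K_v)$. It is a finite covering space of $\mc B_v$ (see \cite[\S12]{BG13} and \cite[\S8]{PS14}). We give it the probability measure for which $f$ is Haar-distributed and $\xi$ is uniform.

\begin{proposition}\label{prop-count}
Let $\Sigma\subset\prod_{v\mid2}\mc E_v$ be compact. The set of $f\in\mc F_g(K)$ for which some nonzero $\xi\in\Sel_2J_f$ satisfies $(f,\xi_v)_{v\mid2}\in\Sigma$ has upper density at most $2\vol(\Sigma)$.
\end{proposition}

\begin{proof}
Let $\SO$ be the special orthogonal group of the form $\langle e_i,e_j\rangle=\delta_{i+j,2g+2}$ in dimension $2g+1$. Let $\mc V$ be the space of self-adjoint operators. Its dimension is $r=1+2+\dots+(2g+1)$.

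We recall the parametrization of \cite{BG13}; the trace condition imposed there is removed by adding scalars. Let $f$ be monic and separable over a field $E$ of characteristic zero, and put $E[\theta]=E[x]/f$. An operator with characteristic polynomial $f$ has stabilizer $J_f[2]$. The $\SO(E)$-orbits of such operators correspond to the kernel of $\HH^1(E,J_f[2])\to\HH^1(E,\SO)$. This kernel contains $J_f(E)/2J_f(E)$, and so by Hasse--Minkowski it contains $\Sel_2J_f$ when $E=K$. The class of a Mumford triple with $U$ prime to $f$ corresponds to multiplication by $\theta$ on $E[\theta]$, with the form
\[
(\alpha_1,\alpha_2)\longmapsto\text{the coefficient of }\theta^{2g}\text{ in }(-1)^e\alpha_1\alpha_2/U(\theta).
\]
An operator $T$ with $\langle Te_i,e_j\rangle=0$ for all $i,j\leq g$ corresponds to the zero class.

\medskip\noindent\emph{Integral representatives.} Let $v$ be an odd finite place. Then $G(\pi)\subset2G$. By Corollary~\ref{cor-lift}, every class in $G/2G$ is represented by a triple over $R$, and by a dimension count we may take $U$ prime to $f$. The ideal $(U(\theta),V(\theta))$ of $R[\theta]$ has index $|\Res(U,V)|^{-1}$, and its square lies in $U(\theta)R[\theta]$. Since $U(\theta)$ has norm $\pm\Res(U,V)^2$, this ideal is a unimodular lattice for the form above. Unimodular lattices in the same quadratic space are isometric, so the orbit meets $\mc V(\O_v)$.

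\medskip\noindent\emph{Test functions.} Normalize Haar measures so that each $\O_v$ has volume $1$ and $\O_K$ has covolume $1$ in $K\otimes\mathbb R$. Let $d\gamma$ be an invariant top form on $\SO$ over $\Q$. The ratio of the volume form of $\mc V$ to $d\gamma\,df$ is a unit on $\{\operatorname{disc}f\neq0\}$ and is homogeneous of degree $0$, so it is constant. We scale $d\gamma$ to make it $1$. Then
\begin{equation}\label{eq-orb}
\int_{\mc V(K_v)}\phi=\int\frac1{\#J_f(K_v)[2]}\sum_{T}\int_{\SO(K_v)}\phi(\gamma^{-1}T)\,d\gamma\,df,
\end{equation}
where $T$ runs over the orbits with characteristic polynomial $f$.

By outer regularity and subdivision, we may assume that $\Sigma=\prod_{v\mid2}\Sigma_v$ with each $\Sigma_v$ compact and open. For $v\mid\infty$, define $\mc B_v$ and $\mc E_v$ using the separable polynomials with all $|a_i|\leq1$. Let $S$ be a large finite set of places containing those above $2$ and $\infty$. For $v\in S$ with $v\nmid2$, let $\Sigma_v\subset\mc E_v$ be the preimage of a compact subset of $\mc B_v$ of nearly full measure, chosen open if $v$ is finite and Jordan measurable otherwise.

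For $v\in S$, choose a continuous compactly supported $\phi_v\geq0$ on $\mc V(K_v)$, locally constant if $v$ is finite, whose orbital integrals are the indicator function of $\Sigma_v$. At infinite places, take a close continuous majorant of this indicator function instead. For $v\notin S$, let $\phi_v$ be the indicator function of $\mc V(\O_v)$ divided by $\vol\SO(\O_v)=1+O(q_v^{-2})$. Its orbital integrals are at least $1$ on $\mc E_v$. Put $\phi=\prod\phi_v$. We have $\#(J(K_v)/2J(K_v))=|2|_v^{-g}\,\#J(K_v)[2]$ at every place. So by \eqref{eq-orb} and the product formula, we can arrange that
\[
\int_{\mc V(\mathbb A)}\phi\leq(1+\varepsilon)\vol(\Sigma)\prod_{v\mid\infty}\vol(\mc B_v).
\]

\noindent\emph{The count.} The number of curves of height less than $X$ is asymptotic to $X^{nr}\prod_{v\mid\infty}\vol(\mc B_v)$. Discard the reducible $f$. Discard also those $f$ that lie outside one of the chosen compact sets, after rescaling by $X$ at the infinite places. This loses an arbitrarily small density. Let $\phi_X$ be $\phi$ dilated by $X$ at the infinite places. Let $\mc V'\subset\mc V(K)$ be the set of operators with irreducible characteristic polynomial and nonzero class; these have trivial stabilizer in $\SO(K)$. By unfolding, the number of remaining curves that we must count is at most
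\[
\int_{\SO(K)\backslash\SO(\mathbb A)}\ \sum_{T\in\mc V'}\phi_X(\gamma^{-1}T)\,d\gamma .
\]
For fixed $\gamma$, the sum over all of $\mc V(K)$ is asymptotic to $X^{nr}\int\phi$. The Tamagawa number of $\SO$ is $2$. By the reverse Fatou lemma, it now suffices to bound $X^{-nr}$ times the integrand by an integrable function independent of $X$.

\medskip\noindent\emph{The cusp.} On a Siegel set we have $\gamma\in t\Omega$, where $\Omega$ is compact and $t=\operatorname{diag}(t_1,\dots,t_{2g+1})$ is positive real, with $t_it_{2g+2-i}=1$ and $t_i/t_{i+1}\gg1$. The measure is $\ll\Delta(t)^{-n}d^\times t$. Here $\Delta(t)$ is the product of the positive roots, which are the $t_it_l$ with $i<l$ and $i+l\leq2g+1$.

If $\phi_X(\gamma^{-1}T)\neq0$, then $b_{ij}=\langle Te_i,e_j\rangle$ lies in a fixed fractional ideal and all its conjugates are $\ll X/(t_it_j)$. For $T\in\mc V'$, the $b_{ij}$ with $i\leq k$ and $j\leq2g+1-k$ are not all zero, since $T$ does not preserve $\langle e_1,\dots,e_k\rangle$. Nor are the $b_{ij}$ with $i,j\leq g$ all zero. So the integrand vanishes unless $t_k/t_{k+1}\ll X$ for all $k$ and $t_g^2\ll X$. In that case it is
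\[
\ll\prod_{i\leq j}\max\big(1,X/(t_it_j)\big)^n=X^{nr}\prod_{i\leq j}\max(1,t_it_j/X)^n .
\]
The factors with $i+j>2g$ are bounded. For $i+j\leq2g$ we have $\max(1,t_it_j/X)\ll t_it_{j+1}$, and these bounds multiply to $\Delta(t)$. For $(i,j)=(1,g)$ the bound $t_1$ improves to $\max(1,t_1X^{-1/2})\ll t_1^{1-1/(2g)}$, because $t_1\ll X^g$. We obtain the majorant $\Delta(t)^nt_1^{-n/(2g)}$. It is integrable, as $t_1$ is the product of the simple roots.
\end{proof}

\section{A criterion for every point of degree at most \texorpdfstring{$d$}{d} to be expected}\label{sec-crit}

In this section we bound $\delta_{g,d}(K)$ from below by a purely $2$-adic quantity. From now on $1\leq d<g$ and $p=2$. For $f\in\mc B$, put
\[
Z=\{Q\in G\mid 2^kQ\in\Theta_d\text{ for some }k\geq1,\text{ or }\ker H(\log Q)\neq0\}.
\]
The second condition accounts for the limit $k\to\infty$. Let $\beta(f)$ be the proportion of classes in $G/2G$ that meet $\Theta_d(F)\cup Z$. We write $Z_v$ and $\beta_v$ when $F=K_v$. For $(f_v)\in\prod_{v\mid2}\mc B_v$, let $\beta_K$ be the proportion of classes in $\prod_{v\mid2}J(K_v)/2J(K_v)$ that meet
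\begin{equation}\label{eq-bad}
\prod_{v\mid2}\Theta_d(K_v)\ \cup\ \prod_{v\mid2}Z_v .
\end{equation}
Clearly $\beta_K\leq\prod_{v\mid2}\beta_v$.

We first dispose of torsion points. Related statements appear in \cite[\S7]{PS14} and \cite[Theorem~2.3]{CEFS13}.

\begin{lemma}\label{lem-tors}
For almost every $f\in\mc B$, the variety $\Theta_{g-1}$ contains no nonzero torsion point of odd order.
\end{lemma}

\begin{proof}
Fix an odd $m>1$, and work over $\mathbb C$. The monodromy of the family surjects onto $\mathrm{Sp}_{2g}(\Z/m\Z)$ by \cite{AC79}. So the points of exact order $m$ form an irreducible finite cover of $\{\operatorname{disc}f\neq0\}$, and it suffices to find one such point outside $\Theta_{g-1}$.

Take $f=x\prod_{i=1}^g(x-r_i^2)^2$, with the $r_i^2$ distinct and nonzero. The curve is $\P^1$ with the points $\pm r_i$ glued in pairs, and its $\Pic^0$ is $\mathbb G_m^g$. The sections of the twist of $(u_i)\in\mathbb G_m^g$ by $(g-1)P_\infty$ are the polynomials $h$ of degree less than $g$ with $h(r_i)=u_ih(-r_i)$ for all $i$. The determinant of this system has degree at most one in each $u_i$, and it is nonzero at $u=0$. It is therefore nonzero somewhere on $\{\zeta_m,\zeta_m^{-1}\}^g$. The $m$-torsion of the relative $\Pic^0$ is \'etale over the base. So this point deforms to a point of order $m$ on nearby smooth curves, where its twist still has no sections.
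\end{proof}

\begin{proposition}\label{prop-crit}
We have $\delta_{g,d}(K)\geq\E\max(0,1-2\beta_K)$, where $\E$ denotes the mean over $\prod_{v\mid2}\mc B_v$. In particular,
\[
1-\delta_{g,d}(K)\leq2\prod_{v\mid2}\E\beta_v .
\]
\end{proposition}

\begin{proof}
Fix $v\mid2$. The space of pairs $(f,Q)$ with $Q\in J_f(K_v)$ is proper over $\mc B_v$. The groups $G(\pi)$ form an open subset of it, and $\log$ is continuous on it. So locally on $\mc B_v$ there is an integer $m\geq1$ with $mG\subset G(\pi)$. In particular, the odd torsion has locally bounded order. Let $\mc T_v$ be the set of $f$ for which $\Theta_d(K_v)$ contains a nonzero point of odd order. It is then closed, and it has measure zero by Lemma~\ref{lem-tors}.

We claim that if $(f_i,Q_i)\to(f,Q)$, with $Q_i\in Z_v$ and $f\notin\mc T_v$, then $Q\in Z_v$. After passing to a subsequence, the only case that needs proof is $P_i=2^{k_i}Q_i\in\Theta_d$ with $k_i\to\infty$. Any limit point of the $P_i$ lies in $\Theta_d$ and is killed by the odd part of $m$, so it is zero. Thus for large $i$ the point $P_i$ lies in $G(\pi)$, with coordinate $2^{k_i}\log Q_i$. Lemma~\ref{lem-eq} with $T=0$ gives primitive vectors $s_i$ with $H(\log Q_i)s_i\to0$. Hence $\ker H(\log Q)\neq0$, which proves the claim.

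Let $Y\subset\prod_{v\mid2}(\mc B_v\smallsetminus\mc T_v)$ be compact and open. By the claim, the classes meeting \eqref{eq-bad} form a compact set $\Sigma$ above $Y$, of volume $\int_Y\beta_K$. Suppose that $f\in\mc F_g(K)$ maps into $Y$ and that $0\neq P\in\Theta_d(K)$. Then $P$ is not torsion of odd order. By the Mordell--Weil theorem, $P=2^kQ$ with $k\geq0$ and $Q\notin2J(K)$. The Selmer class of $Q$ is nonzero and maps into $\Sigma$. Proposition~\ref{prop-count} now gives $\delta_{g,d}(K)\geq\int_Y(1-2\beta_K)$. Finally, let $Y$ approximate the set where $2\beta_K<1$.
\end{proof}

\section{Controlling \texorpdfstring{$\beta$}{beta} for arbitrary reduction}\label{sec-all}

The aim of this section is the following bound. Put $N=\#(R/2)=2^{[F:\Q_2]}$.

\begin{proposition}\label{prop-mean}
We have $\E\beta\ll d\min(g^3,N^d)\,N^{d-g}$.
\end{proposition}

Give $L$ volume $1$, and let $\mu$ be the Haar measure on $G$ with $\mu(G^0)=1$. By Lemma~\ref{lem-log}$(a)$, the logarithm preserves measure locally. We have $\#(G^0/2G^0)=N^g\#G^0[2]\leq N^g\#G[2]=\#(G/2G)$. Hence, for every $Y\subset G$,
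\begin{equation}\label{eq-prop}
\text{the proportion of classes in $G/2G$ that meet $Y$ is at most }\mu(Y+2G^0).
\end{equation}
Call a set $Y\subset L$ \emph{thin} if $\vol(Y+\varpi L)\leq2|\varpi|^{g-d}$ for every $\varpi$ dividing $4$.

\begin{lemma}\label{lem-thin}
Let $b=a+g-d-1$, and let $M_0$ be a $b\times a$ matrix over $F$. Let $\Phi$ be a $b\times a$ matrix of integral power series converging on $L$. Suppose that $\bar\Phi$ is linear and that $\lambda\mapsto\bar\Phi(\lambda)s$ is surjective for every nonzero $s\in\F_q^a$. Then the set of $\lambda\in L$ such that $(M_0+\Phi(\lambda))s\in4R^b$ for some primitive $s\in R^a$ is thin.

In particular, $\{\lambda\in L\mid T+\varpi_0\lambda\in\Theta_d\}$ is thin for every $T\in G$ and every nonzero $\varpi_0\in\pi R$.
\end{lemma}

\begin{proof}
Let $\varpi\mid4$ be a nonunit, and weaken the condition to $(M_0+\Phi(\lambda))s\in\varpi R^b$. This depends only on $\lambda$ modulo $\varpi$. Any solution $s$ is a primitive element of the rank-$a$ lattice $\Lambda=\{s\in R^a\mid M_0s\in R^b\}$. The condition depends only on the class of $s$ in $\P(\Lambda/\varpi\Lambda)$, a set with at most $2|\varpi|^{1-a}$ elements. For a fixed primitive $s\in R^a$, the map $\lambda\mapsto\Phi(\lambda)s$ has surjective linear reduction. It therefore carries Haar measure to Haar measure, and the condition holds on a set of volume $|\varpi|^b$. The total volume is at most $2|\varpi|^{b-a+1}$.

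For the last claim, take $M$ from Lemma~\ref{lem-eq}, and put $M_0=M(0)/\varpi_0$ and $\Phi(\lambda)=(M(\varpi_0\lambda)-M(0))/\varpi_0$. Viewing $s$ as a polynomial, we have $\bar\Phi(\lambda)s=(\lambda(Usx^i))_{0\leq i<b}$. This is surjective in $\lambda$, because the polynomials $Usx^i$ are linearly independent.
\end{proof}

Let $\nu_e$ be the number of polydisks of degree $e$, and let $c=[G:G^0]=q^{-g}\sum_{e\leq g}\nu_e$.

\begin{lemma}\label{lem-point}
For every $f\in\mc B$, the following hold.
\begin{enumerate}
\item[$(a)$] The proportion of classes in $G/2G$ that meet $\Theta_d(F)$ is at most $2N^{d-g}q^{-d}\sum_{e\leq d}\nu_e$.
\item[$(b)$] The proportion that meet $Z$ is $\ll d\,c\log(2c)\min(\tau,N^d)\,N^{d-g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Only polydisks of degree at most $d$ meet $\Theta_d$. Apply Lemma~\ref{lem-thin} with $\varpi_0=\pi$, and take $\varpi=2/\pi$ in the definition of thinness. In each such polydisk, the set $\Theta_d(F)+G(2)$ has measure at most $2q^{-g}(q/N)^{g-d}$. Now use \eqref{eq-prop} and $2G^0\subset G(2)$.

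$(b)$ Let $Y\subset L$ be thin, and let $Y'$ be its preimage in $G^0$ under $\log$. Then
\begin{equation}\label{eq-pull}
\mu(Y'+2G^0)\leq2\min(\tau,N^d)\,N^{d-g}.
\end{equation}
Indeed, $\log$ is $\tau$-to-one on $G^0$ and maps $Y'+2G^0$ into $Y+2L$, which gives the first bound. For the second, $Y$ meets at most $2N^{2d}$ cosets of $4L\subset2\log G^0$, and the preimage of a coset of $2\log G^0$ has measure at most $N^{-g}$.

Write $G=G'\times G''$, with $G'$ finite of odd order and $G''\supset G^0$ a pro-$2$ group. Projection to $G''$ changes neither logarithms nor classes modulo $2G$. There are $c$ pairs consisting of a point $T\in G'$ and a coset $Q_0+G^0\subset G''$; fix one. For $Q\in Q_0+G^0$, put $\lambda=\log(Q-Q_0)\in L$. The condition $\ker H(\log Q)\neq0$ confines $\lambda$ to a thin set. By \eqref{eq-prop} and \eqref{eq-pull}, it remains to show that the conditions $T+2^kQ\in\Theta_d$, for all $k\geq1$, together confine $\lambda$ to $O(d\log2c)$ thin sets. Each single $k$ gives a thin set, since $2^k(Q-Q_0)\in G(2)$ has coordinate $2^k\lambda$.

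Let $2^m=[G'':G^0]\leq c$, and suppose that $k\geq2m+2$. Then $\log Q\in2^{-m}L$ and $2^kQ\in G(2)$. We may assume that the polydisk of $T$ has degree at most $d$. Let $M$ be the matrix of Lemma~\ref{lem-eq} at $T$, and let $M_1$ be its linear term. At $z=2^k\log Q$, the higher terms are divisible by $2^{2k-2m}$, hence by $2^{k+2}$. So $T+2^kQ\in\Theta_d$ implies that
\begin{equation}\label{eq-scale}
\big(2^{-k}M(0)+M_1(\log Q)\big)s\in4R^b\quad\text{for some primitive }s.
\end{equation}
Choose bases in which $M(0)$ is diagonal, with entries $\epsilon_1,\dots,\epsilon_a$, and normalize $\ord2=1$. Set aside the $k$ for which $k-2m-2<\ord\epsilon_i<k+2$ for some $i$. There are at most $(2m+4)a$ of them.

For any other $k$, let $I=\{i\mid\ord\epsilon_i\leq k-2m-2\}$. For $i\in I$, row $i$ of \eqref{eq-scale} gives $s_i\in2^{m+2}R$. Replacing these coordinates by zero keeps $s$ primitive and does not change $M_1(\log Q)s$ modulo $4$. For $i\notin I$ we have $2^{-k}\epsilon_i\in4R$. Therefore the matrix $M_1(\log Q_0)+M_1(\lambda)$, with the rows and columns in $I$ deleted, kills a primitive vector modulo $4$. The hypotheses of Lemma~\ref{lem-thin} survive this deletion, so $\lambda$ lies in a thin set that depends only on $I$. The sets $I$ are nested, so there are at most $a+1$ of them. Since $a\leq d/2+1$, we have used $O(d(m+1))$ thin sets in all.
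\end{proof}

\begin{lemma}\label{lem-mass}
We have $\E\nu_e\leq q^e$ and $\E\nu_e^2\ll q^{2e}$. Hence $\E c^2\ll1$.
\end{lemma}

\begin{proof}
Let $(U,V,W)$ be a Haar-random Mumford triple of degree $e$ over $R$, and let $\rho$ be the density of $f=V^2+UW$. Let $x_i$ be the roots of $U$, and put $y_i=V(x_i)$. For fixed $U$, the Jacobian of $(V,W)\mapsto f$ is, up to sign, the determinant $\prod2y_i$ of multiplication by $2V$ on $F[x]/U$. Therefore
\[
dU\,dV\,dW=\pm\prod_{i<j}(x_i-x_j)\bigwedge_i\frac{dx_i}{2y_i}\wedge df
=\pm\bigwedge_{j=0}^{e-1}\Big(\sum_i\frac{x_i^j\,dx_i}{2y_i}\Big)\wedge df .
\]
On a fiber, the $j$th form on the right is $\pm dz_j$. By Corollary~\ref{cor-lift}, each polydisk of degree $e$ contributes $q^{-e}$ to $\rho(f)$. So $\nu_e\leq q^e\rho$ almost everywhere. As $\E\rho=1$, it remains to prove that $\E\rho^2\ll1$.

Let $\chi$ be a character of the group $R[x]_{\leq2g}$ of polynomials of degree at most $2g$. Averaging over $W$ gives
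\[
|\hat\rho(\chi)|\leq\Pr\big(\chi\text{ kills }U\cdot R[x]_{\leq2g-e}\big)\cdot|\E\chi(V^2)| .
\]
Suppose that the event occurs for some $U_0$. Then $\chi$ is a character of $R[x]/U_0$. Let $I$ be the largest ideal of $R[x]$ that it kills, and let $A=R[x]/I$, a finite ring. Since $2g-e\geq e-1$, the event implies that $U\in I$. Both $U$ and $V$ are uniformly distributed in $A$. By Parseval's identity,
\[
\E\rho^2\leq\sum_I\frac{S_I}{(\#A)^2},\qquad S_I=\sum_\chi|\E\chi(V^2)|^2,
\]
where $\chi$ runs over the characters of $A$ that kill no nonzero ideal.

For such a $\chi$ we have $|\E\chi(V^2)|^2=\E\chi(Y^2+2VY)\leq\Pr(2Y=0)$, with $Y$ uniform in $A$. Hence $S_I\leq\#A/\#(2A)$. Summing instead over all characters gives
\[
S_I\leq\#A\cdot\Pr(V_1^2=V_2^2)\leq\#A\cdot\#(A/2A)^{-1/4}.
\]
The last step holds because squaring is additive on $A/2A$, and $1,\pi,x,\pi x$ generate $A/2A$ as a module over its subring of squares. The two bounds together give $S_I\leq(\#A)^{4/5}$. Finally, Segal \cite{Seg97} proved that
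\[
\sum_I\#(R[x]/I)^{-s}=\prod_{j\geq1}\big(1-q^{j(1-s)}\big)^{-1}\qquad(s>1),
\]
where $I$ runs over the ideals of finite index. At $s=6/5$ this is bounded independently of $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-mean}]
By Lemma~\ref{lem-mass}, the bound in Lemma~\ref{lem-point}$(a)$ has mean at most $4N^{d-g}$, and $c\log2c$ has bounded $L^{3/2}$-norm. The number $\tau^3$ is at most the number of ordered factorizations of $\bar f$ into eight monic factors. The latter has mean $\binom{2g+8}{7}\ll g^7$. H\"older's inequality gives $\E[\tau c\log2c]\ll g^3$, and the proposition follows.
\end{proof}

\section{Controlling \texorpdfstring{$\beta$}{beta} for regular and mildly singular models}\label{sec-reg}

Proposition~\ref{prop-mean} is empty when $N^{g-d}$ is small compared with $g$. In this section we remove the powers of $g$ on a set of $f$ whose measure does not shrink as $g$ grows.

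\subsection{The proportion of regular models}

The derivative $\bar f'$ is the square of a uniformly distributed monic polynomial of degree $g$. The special fiber of $\mc C$ has one singular point above each monic irreducible $P\mid\bar f'$, and no others. Put $\|P\|=q^{\deg P}$, and use the same letter for a monic lift of $P$. We can write $f=V_P^2+a_PP^2+\pi h_P$, with $V_P$ and $a_P$ depending only on $\bar f$. With $Y=y-V_P$, the equation of $\mc C$ becomes
\begin{equation}\label{eq-sing}
Y^2+2V_PY=a_PP^2+\pi h_P .
\end{equation}
So $\mc C$ is regular at the point $(\pi,P,Y)$ if and only if $P\nmid\bar h_P$. Given $\bar f$, the classes $\bar h_P\bmod P^2$ are uniform and independent, because $\sum2\deg P\leq2g$. The conditional probability that $\mc C$ is regular is therefore
\[
w(\bar f)=\prod_{P\mid\bar f'}\big(1-\|P\|^{-1}\big).
\]

\begin{lemma}\label{lem-w}
We have $\E w=1-1/q$ and $\E w^{-2}<9.2$. For every function $u$ of $\bar f$ with $0\leq u\leq1$, we have $\E[wu]\geq(\E u)^{3/2}/3.1$.
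\end{lemma}

\begin{proof}
A monic squarefree $D$ divides $\bar f'$ with probability $q^{-\deg D}$ if $\deg D\leq g$, and with probability zero otherwise. The M\"obius function sums to zero over the monic polynomials of any degree at least $2$. Expanding $w$ therefore gives $\E w=1-q\cdot q^{-2}$. Expanding $w^{-2}$ gives
\[
\E w^{-2}\leq\prod_P\Big(1+\|P\|^{-1}\big((1-\|P\|^{-1})^{-2}-1\big)\Big).
\]
There are at most $q^j/j$ primes of degree $j$. Also $(1-t)^{-2}-1$ is at most $4t$ for $0\leq t\leq1/4$, and at most $5t/2$ for $0\leq t\leq1/8$. So the product is at most $\exp(4/3)$ if $q\geq4$, and at most $(5/2)^2(43/36)\exp(5/24)<9.2$ if $q=2$. The last claim follows from $\E u\leq\E u^{2/3}\leq(\E[wu])^{2/3}(\E w^{-2})^{1/3}$.
\end{proof}

\subsection{Regular models}

Let $\mc H_d=\{\lambda\in L/\pi L\mid\ker H(\lambda)\neq0\}$. Put $m=\lfloor d/2\rfloor$, and let $\lambda_0,\dots,\lambda_l$ be the entries that occur in $H(\lambda)$. Thus $l=g-1$ if $d$ is even, and $l=g-2$ if $d$ is odd. We use the following results of \cite[Propositions~1 and~2, Theorem~1]{Elk02}.
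\begin{itemize}
\item The set $\mc H_d$ has density $q^{d-g}$. In particular, a random square Hankel matrix is singular with probability $1/q$.
\item For $\lambda\in\mc H_d$, the kernel of $H(\lambda)$, viewed as a space of binary forms of degree $m$, consists of the multiples of a single form $s_0$. Moreover $\lambda$ kills all multiples of $s_0$ of degree $l$.
\item Let $q=2$. View a polynomial $h$ of degree at most $l$ as a binary form of degree $l$, and let $\omega_j(h)$ be its number of divisors of degree $j$. The mean of $(-1)^{\lambda(h)}$ over $\lambda\in\mc H_d$ is $2^{-m}(\omega_m(h)-\omega_{m-1}(h))$.
\end{itemize}
So if $q=2$ and $E\subset L/\pi L$ is a subspace with annihilator $E^\perp$, then
\begin{equation}\label{eq-fourier}
\frac{\#(E\cap\mc H_d)}{\#E}=2^{d-g}\Big(1+2^{-m}\sum_{\substack{0\neq h\in E^\perp\\ \deg h\leq l}}\big(\omega_m(h)-\omega_{m-1}(h)\big)\Big).
\end{equation}
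A nonzero form of degree $O(g)$ over $\F_2$ has $2^{o(g)}$ divisors \cite[Lemma~7]{Elk02}. Hence \eqref{eq-fourier} equals $2^{d-g}(1+o(1))$ as $g\to\infty$, provided that $d\geq g/2$ and $\#E^\perp=2^{o(g)}$. This applies to $E=\operatorname{im}\psi$, for which $\#E^\perp=\tau$.

Choose $\bar f$ and $\bar Q\in\mc J(\F_q)$ uniformly at random, and write $\Pr_{\bar f}$ for probability conditional on $\bar f$. This is the same as choosing uniformly among all Mumford triples over $\F_q$ with $U$ and $W$ coprime. Two random monic polynomials of positive degrees are coprime with probability $1-1/q$. Together with Lemma~\ref{lem-log}$(b)$, this gives
\begin{equation}\label{eq-law}
\Pr(\deg\bar Q\leq e)=q^{e-g},\quad\text{and, given $U$ and $W$, the vector $\psi(\bar Q)$ is uniform in }U^\perp .
\end{equation}
Let $\sA$ be the event $\deg\bar Q\leq d$, and let $\sB$ be the event $\psi(\bar Q)\in\mc H_d$. Put $\gamma(\bar f)=1-\Pr_{\bar f}(\sA\cup\sB)$.

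\begin{lemma}\label{lem-reg}
If $\mc C$ is regular, then $\Theta_d(F)+2G$ reduces into $\sA$ and $Z+2G$ reduces into $\sB$. In particular $\beta(f)\leq1-\gamma(\bar f)$. We always have $\E\gamma\geq(1-1/q)^2$. If $q=2$ and $d=g-2$, then $\E\gamma\geq17/32$.
\end{lemma}

\begin{proof}
If $\mc C$ is regular, then $G=G^0$, and so $2G\subset G(2)$. The claim about $\sA$ follows from Lemma~\ref{lem-eq}. If $2^kQ\in\Theta_d$ with $k\geq1$, the same lemma with $T=0$ and $z=2^k\log Q$ gives
\begin{equation}\label{eq-cone}
H(\log Q)s\equiv0\pmod2\quad\text{for some primitive }s.
\end{equation}
Thus \eqref{eq-cone} holds on all of $Z+2G$, and it implies $\sB$.

By \eqref{eq-law}, the points of degree $g$ contribute $(1-1/q)(1-q^{d-g})$ to $\E\gamma$. Now let $q=2$ and $d=g-2$, and suppose that $\deg U=g-1$. Apply \eqref{eq-fourier} to $E=U^\perp$. If $g$ is odd, the sum is empty. If $g$ is even, then $m\geq1$ and the sum is $\omega_m(U)-\omega_{m-1}(U)$. This is at most $2^{m-1}$: at most $2^{m-1}$ divisors of degree $m$ are prime to $x$, and division by $x$ injects the others into the divisors of degree $m-1$. In both cases $\sB$ has conditional probability at most $3/8$. Hence $\E\gamma\geq\frac12\cdot\frac34+\frac14\cdot\frac58=\frac{17}{32}$.
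\end{proof}

When $q=2$ and $d=g-1$ we need to know that $\sA$ and $\sB$ overlap. Let $\sO\subset\sA\cap\sB$ be the event that either $\bar Q=0$, or $U$ is a nonsquare of degree $g-1$ and $\ker H(\psi(\bar Q))$ has dimension one.

\begin{lemma}\label{lem-theta}
Let $q=2$ and $d=g-1$.
\begin{enumerate}
\item[$(a)$] We have $\Pr(\sA)=1/2$. As $g\to\infty$, we have $\Pr(\sB)\to1/2$ and $\Pr(\sO)\to3/32$.
\item[$(b)$] If $\bar f=x^{2g+1}$, then $\Pr_{\bar f}(\sA)=\Pr_{\bar f}(\sB)=1/2$ and $\Pr_{\bar f}(\sO)>0$.
\item[$(c)$] If $F/\Q_2$ is ramified and $\mc C$ is regular, then $\beta(f)\leq\frac12\Pr_{\bar f}(\sA)+\frac12\Pr_{\bar f}(\sB)-\frac14\Pr_{\bar f}(\sO)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The first two claims follow from \eqref{eq-law} and \eqref{eq-fourier}. The kernel of $H(\lambda)$ has dimension one exactly on $\mc H_{g-1}\smallsetminus\mc H_{g-3}$. By \eqref{eq-fourier}, this set fills a proportion $3/8+o(1)$ of any hyperplane. Also $\deg U=g-1$ with probability $1/4$, and such a $U$ is a square with probability $o(1)$.

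$(b)$ Here $\tau=1$, so $\psi$ is bijective and $\Pr_{\bar f}(\sB)=1/2$. To count triples, write $U=x^jU_1$ with $U_1(0)\neq0$. Then $U_1$ must be squarefree, and it determines $V\bmod U_1$. If $j>0$, coprimality with $W$ forces $j=2i$ and $\ord_xV=i$, which leaves $2^{i-1}$ choices for $V\bmod x^j$. So the number of points of degree $e$ is the coefficient of $t^e$ in
\[
\frac{1-2t^2}{(1-2t)(1+t)}\Big(1+\frac{t^2}{1-2t^2}\Big)=\frac{1-t}{1-2t}.
\]
Exactly $2^{g-1}$ points therefore have degree less than $g$.

$(c)$ Now $2G\subset G(\pi^2)$. Parametrize each polydisk as $T+\pi\lambda$ with $\lambda\in L$. We find conditions on $\bar\lambda$ that hold on $\Theta_d$ and on $Z$.

For a polydisk in $\sA$ of degree $e$, choose $T\in\Theta_e$ by Corollary~\ref{cor-lift}. Then $h^0(T+dP_\infty)\geq a$, so $M(0)=0$. Hence on $\Theta_d$ the square Hankel matrix $(\bar\lambda(Ux^{i+j}))$ is singular. This condition holds on half of the polydisk.

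For a polydisk in $\sB$, let $r=\dim\ker H(\psi(\bar Q))$, and let $s_0$ be the form that generates this kernel. Lift $s_0$ to $R$, and choose $T$ so that $\log T$ kills all multiples of $s_0$ of degree $l$. Suppose that \eqref{eq-cone} holds at $T+\pi\lambda$. Then $\bar s=\bar s_0u$ for a nonzero form $u$ of degree $r-1$. Pairing with $s_0u'$ and dividing by $\pi$ gives $\bar\lambda(\bar s_0^2uu')=0$ for every form $u'$ of degree $r-1$. So an $r\times r$ Hankel matrix is singular. This condition again holds on half of the polydisk.

For a polydisk in $\sO$, the two halves share at least a quarter of the polydisk. If $\bar Q=0$, they coincide. Otherwise they are affine hyperplanes with distinct linear parts $\bar\lambda(U)$ and $\bar\lambda(\bar s_0^2)$.
\end{proof}

\subsection{Models with ordinary double points}

Let $F=\Q_2$. Call $f$ \emph{mild} if, at each nonregular point of $\mc C$, the projectivized tangent cone is a smooth conic. Let $e_0(f)$ be the sum of the degrees of the nonregular points.

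\begin{proposition}\label{prop-mild}
The mild $f$ have measure $3/4$, and $\E e_0\leq1$. Fix $t\geq1$, let $g$ be large in terms of $t$, and let $d\geq g/2$. If $f$ is mild and $e_0(f)\leq t$, then the proportion of classes in $G/2G$ that meet $Z$ is $\ll2^{t+d-g}$.
\end{proposition}

\begin{proof}
At a nonregular point, write $h_P=b_PP+2c_P$ in \eqref{eq-sing}. The tangent cone is
\[
Y^2+V_P\pi Y+a_PP^2+b_P\pi P+c_P\pi^2=0,
\]
in the variables $Y,P,\pi$ over $\F_2[x]/P$. It is singular exactly when $b_P^2=a_PV_P^2$. So just one class $\bar h_P\bmod P^2$ is excluded. As in Lemma~\ref{lem-w}, the mild $f$ have measure $\E\prod_{P\mid\bar f'}(1-\|P\|^{-2})=1-2\cdot2^{-3}=3/4$. Also $\E e_0\leq\sum_P\|P\|^{-2}\deg P\leq1$.

Let $f$ be mild. Blowing up the nonregular points gives a regular model. Its exceptional curves are smooth conics over the fields $\F_2[x]/P$, of multiplicity one and self-intersection $-2$. The singularities are rational, so a line bundle of degree zero on all these conics descends to $\mc C$ \cite[Theorem~12.1]{Lip69}. Thus a class of degree zero lies in $G^0$ if the closure of a divisor representing it has even degree on each conic. Each conic has a rational point off the line $\pi=0$, and this lifts to a closed point of $C$ of degree $\deg P$. It follows that $2G\subset G^0$, that $c\leq2^t$, and that every coset of $G^0$ contains a point $Q_0\in\Theta_t$.

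Fix $Q_0$. Let $Q\in Z\cap(Q_0+G^0)$, and put $\lambda=\log(Q-Q_0)$. We claim that $\lambda$ satisfies one of three conditions of the form
\begin{equation}\label{eq-three}
(M_0+\Phi(\lambda))s\equiv0\pmod2\quad\text{for some primitive }s,
\end{equation}
where $\bar\Phi(\lambda)=(\lambda(Ux^{i+j}))$ for some $U$, and $\dim\ker M_0\geq d/2-4t$. If $2^kQ\in\Theta_d$ with $k\in\{1,2\}$, use Lemma~\ref{lem-eq} at $2^kQ_0\in\Theta_{4t}$, with $M_0=2^{-k}M(0)$. In all other cases use the matrix $M$ at the origin. Since $\log G\subset\frac12L$, we get $H(\log Q)s\equiv0\pmod2$, and also $H(\log Q_0)\equiv M(8\log Q_0)/8\pmod2$. Take the latter matrix as $M_0$. Its kernel has dimension $h^0(8Q_0+dP_\infty)$, and $8Q_0\in\Theta_{8t}$. This proves the claim.

We now repeat the count of Lemma~\ref{lem-thin}, with $\bar\lambda$ uniform in $E=\operatorname{im}\psi$. For fixed $s\in\Lambda/2\Lambda$ with nonzero image $\bar s\in\F_2^a$, condition \eqref{eq-three} prescribes the $b$ values $\bar\lambda(U\bar sx^i)$. This has probability at most $\tau2^{-b}$. It has probability $2^{-b}$ unless $\bar s$ divides a nonzero element of $E^\perp$, and there are only $2^{o(g)}$ such $\bar s$. The map $\Lambda/2\Lambda\to\F_2^a$ has rank at least $\dim\ker M_0\geq g/4-4t$. So \eqref{eq-three} has probability at most
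\[
2^{a-b}\big(1+2^{o(g)-g/4+4t}\big)\ll2^{d-g}.
\]
These conditions are invariant under $2G^0$. Sum over the three conditions and the $c$ cosets, and apply \eqref{eq-prop}.
\end{proof}

\section{Proof of Theorems~\ref{thm-Q} and~\ref{thm-K}}

It remains to insert the local estimates into Proposition~\ref{prop-crit}.

\begin{proof}[Proof of Theorem~\ref{thm-Q}]
Part $(c)$ follows from Propositions~\ref{prop-crit} and~\ref{prop-mean}.

For $(a)$ we may assume that $d=g-2$. Put $u=\max(0,2\gamma-1)$. By Lemma~\ref{lem-reg}, we have $\E u\geq1/16$, and $\max(0,1-2\beta)\geq u$ whenever $\mc C$ is regular. Proposition~\ref{prop-crit} and Lemma~\ref{lem-w} give
\[
\delta_{g,g-2}(\Q)\geq\E[wu]\geq\frac1{64\cdot3.1}>\frac1{200}.
\]

For $(b)$, note that $g\geq k$, so $g$ is large when $k$ is. Part $(c)$ settles the case $d<g/2$. Suppose that $d\geq g/2$, and fix an integer $t>2/\varepsilon$. By Proposition~\ref{prop-mild}, the mild $f$ with $e_0\leq t$ have measure at least $3/4-1/t$. By Lemmas~\ref{lem-point}$(a)$ and~\ref{lem-mass}, the proportion of classes that meet $\Theta_d(\Q_2)$ has mean at most $4\cdot2^{d-g}$. Propositions~\ref{prop-crit} and~\ref{prop-mild} then give $\delta_{g,d}(\Q)\geq3/4-1/t-O(2^{t-k})$. This exceeds $3/4-\varepsilon$ for large $k$.
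\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-K}]
For $v\mid2$, let $q_v$ be the size of the residue field, and put $t_v=[K_v:\Q_2](g-d)$. By Lemma~\ref{lem-reg}, we have $1-\E\beta_v\geq\E[w\gamma]$. By Lemma~\ref{lem-w}, this is at least $(1/4)^{3/2}/3.1>1/25$, and it is also at least $(1-1/q_v)^2-1/q_v$. Together with Proposition~\ref{prop-mean}, we get
\[
\E\beta_v\leq\min\big(24/25,\ 3/q_v,\ C_0\,g^42^{-t_v}\big)
\]
for an absolute constant $C_0\geq1$. The first two bounds give $\E\beta_v\leq q_v^{-1/20}$. If $2$ is unramified, then $\prod q_v=2^n$, so Proposition~\ref{prop-crit} gives $(c)$.

If $2^{t_v/2}\geq C_0g^4$, the third bound gives $\E\beta_v\leq2^{-t_v/2}$. Otherwise $t_v\ll\log g$, and we use the first bound. In both cases $\E\beta_v\leq\exp(-\kappa t_v/\log g)$ for a small absolute $\kappa$. Since $\sum t_v=n(g-d)$, this gives $(b)$.

For $(a)$ we may assume that $d=g-1$. If some $q_v\geq4$, then $\E\gamma\geq9/16$ at that place. The argument for Theorem~\ref{thm-Q}$(a)$ then gives $\delta_{g,d}(K)\geq8^{-3/2}/3.1$. So suppose that all $q_v$ equal $2$. Since $K\neq\Q$, either some place above $2$ is ramified, or there are two places above $2$. In the first case, let $\beta^*$ be the bound of Lemma~\ref{lem-theta}$(c)$ at a ramified place. In the second case, choose two places, write $\Pr_1$ and $\Pr_2$ for the probabilities $\Pr_{\bar f}$ there, and put
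\[
\beta^*=\Pr\nolimits_1(\sA)\Pr\nolimits_2(\sA)+\Pr\nolimits_1(\sB)\Pr\nolimits_2(\sB)-\Pr\nolimits_1(\sO)\Pr\nolimits_2(\sO).
\]
In either case $\beta_K\leq\beta^*$ when the models at the chosen places are regular. In the second case this follows from \eqref{eq-bad}, Lemma~\ref{lem-reg} and inclusion--exclusion.

The function $u=\max(0,1-2\beta^*)$ depends only on the reductions in $\F_2[x]$. So in each of the two cases its mean depends only on $g$, and not on $K$. This mean is positive for every $g$ by Lemma~\ref{lem-theta}$(b)$, and it has positive lower limit as $g\to\infty$ by Lemma~\ref{lem-theta}$(a)$. It is therefore bounded below by an absolute positive constant. The H\"older argument of Lemma~\ref{lem-w}, applied to the product of the functions $w$ at the chosen places, gives $\E\max(0,1-2\beta_K)\geq(\E u)^{3/2}/9.2$. Proposition~\ref{prop-crit} completes the proof.
\end{proof}

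\end{document}
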